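\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}

\title[Schr\"odinger cocycles over the cat map]{Schr\"odinger cocycles over the cat map at large coupling: analytic versus smooth potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger cocycle with potential $\la v$ over a hyperbolic automorphism of $\T^2$. If $v$ is real-analytic and non-constant, the Lyapunov exponent is at least $\log\la-C$ at every energy. For a generic $C^\infty$ function $v$ there is no lower bound, uniform in the energy, which tends to infinity with $\la$.
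\end{abstract}

\maketitle

\section{Introduction}
Let $T$ be a hyperbolic automorphism of $\T^2=\R^2/\Z^2$, for instance Arnold's cat map, and let $b>1$ be the modulus of its expanding eigenvalue. Given a continuous function $v:\T^2\to\R$, a coupling constant $\la>0$ and an energy $E\in\R$, we put $V=\la v-E$ and
$$
A(x)=\begin{pmatrix}0&1\\-1&V(x)\end{pmatrix},\qquad A^n(x)=A(T^{n-1}x)\cdots A(x).
$$
These are the transfer matrices of the equation
\begin{equation}\label{eq}
\psi_{n+1}+\psi_{n-1}=V(T^nx)\psi_n .
\end{equation}
The Lyapunov exponent with respect to Lebesgue measure is
\begin{equation}\label{LE}
L(V)=\lim_{n\to\infty}\frac1n\int_{\T^2}\log\|A^n\|\,dx=\inf_{n\geq1}\frac1n\int_{\T^2}\log\|A^n\|\,dx .
\end{equation}
By the second formula it is upper semicontinuous in $V$.

If $T$ is replaced by an irrational rotation of the circle and $v$ is real-analytic and non-constant, then $L(\la v-E)\gtrsim\log\la$ for all $E$ and all large $\la$, by a theorem of Sorets and Spencer \cite{ss}. Does the same hold over the cat map? Since the potentials are then much closer to being random, one may even hope that analyticity can be replaced by smoothness and a non-degeneracy condition.

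Let us recall what is known. Small coupling was treated in \cite{cs,bs,adz2}. At any coupling, the exponent is positive outside a discrete set of energies if $v$ is H\"older continuous and non-constant \cite{adz1}, but this gives no lower bound. For large $\la$, a bound of order $\log\la$ holds under general assumptions outside an exponentially small set of energies \cite{shs}. Herman's subharmonic method \cite{h} reaches all energies when $v$ is a trigonometric polynomial. Uniform positivity is also known under monotonicity or anti-H\"older conditions on $v$, see \cite{c1,c2} and, for the doubling map, \cite{z}. Finally, Bjerkl\"ov \cite{b} obtained the bound $(\log\la)/4$ at all energies over the circle maps $x\mapsto bx$, for a large class of $C^1$ functions, provided that $b\geq\la^3$; see \cite{zl} for expanding maps of tori.

Here the map $T$ is fixed while $\la\to\infty$. The answer to the question turns out to be yes for analytic potentials and no for smooth ones.

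\begin{thm}\label{T1}
Let $v$ be real-analytic and non-constant. There are $c,\la_0>0$ such that
$$
\Big|L(\la v-E)-\int_{\T^2}\log|\la v-E|\,dx\Big|\leq\la^{-c}
$$
for all $\la\geq\la_0$ and all $E\in\R$. In particular, $L(\la v-E)\geq\log\la-C$ with $C$ independent of $\la$ and $E$.
\end{thm}

\begin{thm}\label{T2}
\begin{enumerate}
\item Let $R\geq1$ be an integer and let $\mathcal U$ be a non-empty $C^R$-open subset of $C^\infty(\T^2,\R)$. For every sufficiently large $\la$ there are $v\in\mathcal U$ and $E\in\R$ with
$$L(\la v-E)<11(R+1)\log b.$$
\item Let $g(\la)\to\infty$ as $\la\to\infty$. For every $v$ in a residual subset of $C^\infty(\T^2,\R)$ there are $\la_k\to\infty$ and $E_k\in\R$ such that $L(\la_kv-E_k)<g(\la_k)$.
\end{enumerate}
\end{thm}

\begin{rem}
(a) By Theorem \ref{T2}, no condition on $v$ that is open in $C^\infty$, such as being a Morse function, can replace analyticity in Theorem \ref{T1}. We do not claim that the exponents in Theorem \ref{T2} vanish, and we have not optimized the constants.

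(b) The proof of Theorem \ref{T1} follows the plan of \cite{b}, which goes back to the admissible curves of Viana \cite{v}. One iterates a graph under the projective action, uses the expansion in the base to keep its pieces simple, and counts bad subintervals in each generation. In \cite{b}, simple means almost horizontal, and this is what forces $b$ to be large. We use instead a doubling exponent, in the spirit of \cite{df}. For fixed $b$ it stays of size $\log\la$ on average, and this is enough, because a decaying solution has to have exponentially many zeros.

(c) In Theorem \ref{T2} the exponent is lowered by sending the expanding direction onto the contracting one, as in \cite{bo,bv} for continuous and H\"older cocycles and in \cite{wy} for smooth quasi-periodic ones. To do this by a $C^R$-small change of $v$, we first create a tangency of high order between the two directions. Building such a tangency from simpler ones is an idea of Gonchenko, Shilnikov and Turaev \cite{gst}.
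\end{rem}

\section{Preliminaries}

In Sections 2--4 the function $v$ is real-analytic and non-constant, and $\la$ is large. The constants $C,c>0$ depend only on $T$ and $v$. Terms $o(1)$ refer to $\la\to\infty$ and are uniform in $E$ and $x$.

\subsection{The function $v$}
Let $e_u,e_s$ be expanding and contracting eigenvectors of $T$. We take $e_u$ so short that the functions $z\mapsto v(x+ze_u)$ are holomorphic and uniformly bounded, together with their derivatives, for $|\operatorname{Im}z|\leq10$. Put $w=v-E/\la$, so that $V=\la w$. Until Section 4 we assume $\min|w|<1$; then $w$ is bounded by $C$ on these strips.

\begin{lemma}\label{L_v}
There are $q\geq1$ and $c_1>0$ such that for every $x\in\T^2$:
\begin{enumerate}
\item if $|I|\geq1/8$ and $\tau>0$, then $|\{t\in I:|w(x+te_u)|<\tau\}|\leq C\tau^{1/q}|I|$;
\item if $0<\eta<1$ and $|w(x)|<c_1\eta^{3q}$, then $w(x+ze_u)$ has a zero in $|z|<\eta$.
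\end{enumerate}
\end{lemma}
\begin{proof}
The lines in direction $e_u$ are dense, so $v$ is constant on none of them. By compactness there is a $q$ such that at every point one of the first $q$ derivatives of $v$ along $e_u$ has modulus at least $c$. Thus (1) is van der Corput's sublevel estimate. Cauchy's inequalities give $\max_{|z|\leq\eta/2}|w(x+ze_u)|\geq c\eta^q$. If there is no zero in $|z|<\eta$, then Harnack's inequality for $\log(C/|w|)$ bounds this maximum by $C|w(x)|^{1/3}$. This proves (2).
\end{proof}

\subsection{Projective action}
Fix $x\in\T^2$ and put
$$w_n(z)=w(T^n(x+ze_u))=w(T^nx\pm b^nze_u),\qquad V_n=\la w_n .$$
An \emph{admissible pair} consists of two functions $\psi_{-1},\psi_0$ which are holomorphic near the disc $|z|\leq2$ and have no common zero. We continue it by $\psi_{n+1}=V_n\psi_n-\psi_{n-1}$. The graph of $\psi_n/\psi_{n-1}$ describes the $n$th image of the graph of $\psi_0/\psi_{-1}$ under the projective action of the cocycle. We let
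$$
u_n=\log\|(\psi_{n-1},\psi_n)\|,\qquad N_n(t)=\max_{|z-t|\leq2b^{-n}}u_n(z)-u_n(t)\quad(t\text{ real}).
$$
The number $N_n(t)$ measures the complexity of the $n$th image near $t$. Where $|\operatorname{Im}z|\leq10b^{-n}$, the functions $u_n,u_{n+1}$ are subharmonic and
\begin{equation}\label{step}
|u_{n+1}-u_n|\leq\log(C\la).
\end{equation}
After the substitution $z\mapsto s\pm b^{-n}z$, the pair $(\psi_{n-1},\psi_n)$ is admissible at the point $T^n(x+se_u)$. At any $z$ we have
\begin{equation}\label{phases}
\begin{aligned}
|\psi_{n-1}|\leq|\psi_n|&\implies|\psi_{n+1}|\geq(|V_n|-1)|\psi_n|,\\
|\psi_{n+1}|\leq|\psi_n|&\implies|\psi_{n-1}|\geq(|V_n|-1)|\psi_n|.
\end{aligned}
\end{equation}
So as long as the potential is large, growth persists forwards in time and decay persists backwards.

\subsection{Elementary potential theory}
\begin{lemma}\label{L_zoom}
Let $u$ be subharmonic near $|z|\leq2$, and let $N=\max_{|z|\leq2}u-u(0)<\infty$. Then, for $0<\delta<1/4$,
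$$
\int_{-1}^1\Big(\max_{|z|\leq2}u-u(t)\Big)dt\leq CN,\qquad
\int_{-1}^1\Big(\max_{|z-t|\leq\delta}u-u(t)\Big)dt\leq CN\delta\log(1/\delta).
$$
\end{lemma}
\begin{proof}
Write $u=\int\log|z-a|\,d\nu(a)+h$ in $|z|<7/4$, with $h$ harmonic. By Jensen's formula the mass of $\nu$ is at most $CN$. Harnack's inequality then gives $|h-u(0)|+|\nabla h|\leq CN$ in $|z|\leq3/2$. It remains to integrate $\log|t-a|$ and $\log(1+\delta/|t-a|)$ in $t$.
\end{proof}

\begin{lemma}\label{L_two}
Let $\eta<1/30$. Suppose that $u\leq1$ is subharmonic near $|\zeta|\leq1$, and that $u\leq0$ on $[-1,1]$ outside a set $S$ of measure at most $\eta^2$. Then $u\leq C\eta$ for $|\zeta|\leq12\eta$.
\end{lemma}
\begin{proof}
In each half-disc, $u$ is bounded by the harmonic measure of the union of $S$ and the arc. For $|\zeta|\leq1/2$ this is at most $C|\operatorname{Im}\zeta|$ plus the Poisson integral of the indicator of $S$. The latter has integral $|S|$ on every horizontal line. Now use the sub-mean value inequality on a disc of radius $\eta$.
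\end{proof}

We also use Cartan's minimum modulus theorem \cite[Lecture 11]{l} in the following form. If $F$ is holomorphic near $|\zeta|\leq12\eta$ and $F(0)\neq0$, then there is a circle $|\zeta|=\rho$, with $\eta\leq\rho\leq2\eta$, on which
\begin{equation}\label{cartan}
\log|F|\geq\log|F(0)|-C\Big(\max_{|\zeta|\leq12\eta}\log|F|-\log|F(0)|\Big).
\end{equation}

\section{Geometry}
We first show that the expansion in the base keeps the complexity under control.

\begin{lemma}\label{L_compl}
There is an integer $m_0$ such that the following hold for all positive multiples $n$ of $m_0$.
\begin{enumerate}
\item For every admissible pair, $\int_{-3/4}^{3/4}N_n(t)\,dt\leq2^{1-n/m_0}N_0(0)+C\log\la$.
\item For the pair $(0,1)$, we have $\int_{\T^2}N_n(0)\,dx\leq C\log\la$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{step},
$$N_{n+m}(t)\leq\max_{|z-t|\leq2b^{-n-m}}u_n-u_n(t)+2m\log(C\la).$$
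By Lemma \ref{L_zoom}, the mean of the right-hand side over $|t-s|\leq b^{-n}$ is at most $Cmb^{-m}N_n(s)+2m\log(C\la)$. So for a large fixed $m_0$,
\begin{equation}\label{contr}
\frac{b^n}{2}\int_{|t-s|\leq b^{-n}}N_{n+m_0}(t)\,dt\leq\frac12N_n(s)+C\log\la .
\end{equation}
We may assume that $\sum_{i\geq1}b^{-im_0}\leq1/4$. Iterate \eqref{contr}, starting from $n=0$ and $s=0$. The resulting averaging kernel is the uniform law on $[-1,1]$ convolved with a law on $[-1/4,1/4]$, so its density is $1/2$ on $[-3/4,3/4]$. This gives (1).

For the pair $(0,1)$ we have $N_0=0$, and $N_n(t)$ at $x$ equals $N_n(0)$ at $x+te_u$. Integrating \eqref{contr} over $x$ gives (2).
\end{proof}

The next lemma is the heart of the proof of Theorem \ref{T1}. It says that a graph of moderate complexity cannot follow the contracting direction over most of an interval.

\begin{lemma}\label{L_geom}
There are $\eta\in(0,1/30)$ and $\delta_0,c_*\in(0,1)$ with the following property. Assume that $\min|w|<\delta_0$. Let $\sigma=\eta/(2q)$, and let $k\in[\la^\sigma,2\la^\sigma]$ be a multiple of $m_0$. Then for every admissible pair with $N_0(0)\leq\sqrt k$, and every interval $I\ni0$ with $1/8\leq|I|\leq1/4$, the set
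$$Z=\{t\in I:u_k(t)\leq\max_{|z|\leq2}u_0\}$$
has measure at most $(1-c_*)|I|$.
\end{lemma}
\begin{proof}
The number $\eta$ is fixed at the end of the proof, and the constants $C,c$ do not depend on it. Put $\delta_0=c_1\eta^{3q}/2$. The set where $|w|<2\delta_0$ contains a ball of radius $c\delta_0$. Since the linear flow along $e_u$ is uniquely ergodic, every sufficiently long segment in this direction spends a proportion at least $p=c\eta^{6q}$ in that set. Choose $m\leq C\log(1/\eta)$ so that $mb^{-m}/\eta+b^{-m/q}$ is much smaller than $p$, and choose $c_*$ much smaller than $p\eta^2$. Let $n$ be the multiple of $m_0$ closest to $k/8$, and put $j=n+m$. Suppose that $|Z|>(1-c_*)|I|$.

\emph{Step 1: most points decay.} Call $t\in I$ \emph{good} if
\begin{itemize}
\item $|w_i(t)|\geq\la^{-\eta}$ for $0\leq i<k$;
\item $u_0(t)\geq\max_{|z|\leq2}u_0-k$;
\item $|\psi_{i+1}(t)|\leq|\psi_i(t)|$ for $-1\leq i\leq k/4$.
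\end{itemize}
By Lemmas \ref{L_v} and \ref{L_zoom}, the first two conditions fail on a set of measure $o(1)$. If they hold and the third fails, then \eqref{step} and \eqref{phases} give $u_k(t)\geq u_0(t)+(k/4)\log\la$, so $t\notin Z$. Hence the good points have proportion at least $1-2c_*$ in $I$.

\emph{Step 2: choice of a disc.} We claim that there is a $t_0\in I$ such that, in the coordinate $\zeta$ given by $z=t_0+b^{-j}\zeta$:
\begin{enumerate}
\item[(i)] $V_j$ has a zero in $|\zeta|<\eta$;
\item[(ii)] $t_0$ is good, and so are all $\zeta\in[-1,1]$ outside a set of measure $\eta^2$;
\item[(iii)] $u_n\leq u_n(t_0)+\eta\log\la$ for $|\zeta|\leq1$;
\item[(iv)] $|w_i|\geq|w_i(t_0)|/2$ for $|\zeta|\leq1$ and $0\leq i\leq n$;
\item[(v)] $\psi_{-1}$ has no zero in $|\zeta|\leq1$.
\end{enumerate}
By Lemma \ref{L_v}(2), condition (i) holds for a proportion at least $p$ of all $t_0$. We estimate the proportions for which the others fail. For (ii) it is at most $Cc_*/\eta^2+o(1)$, by Markov's inequality. For (iii), Lemmas \ref{L_zoom} and \ref{L_compl}(1) give
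$$
\int_I\Big(\max_{|z-t|\leq b^{-j}}u_n-u_n(t)\Big)dt\leq Cmb^{-m}\int_{-3/4}^{3/4}N_n(t)\,dt\leq Cmb^{-m}\log\la ,
$$
so the proportion is at most $Cmb^{-m}/\eta$. Condition (iv) holds as soon as $|w_i(t_0)|\geq Cb^{i-j}$ for all $i\leq n$, and this fails for a proportion at most $C\sum_{i\leq n}b^{(i-j)/q}\leq Cb^{-m/q}$. Finally, at a good point we have $\log|\psi_{-1}|\geq\max_{|z|\leq2}u_0-k-1$. By Jensen's formula $\psi_{-1}$ has at most $Ck$ zeros in $|z|\leq1/2$, so (v) fails for a proportion at most $Ckb^{-j}=o(1)$. The four proportions add up to less than $p$, which proves the claim.

\emph{Step 3: decay on a circle.} Put $\Lambda=\log\la$ and $h=u_n(t_0)-m\Lambda$. By (iii) and \eqref{phases}, at the good points of $[-1,1]$ we have
\begin{equation}\label{upper}
\log|\psi_{j-1}|\leq h+Cm\eta\Lambda,\qquad\log|\psi_{j+1}|\leq h-2\Lambda+Cm\eta\Lambda .
\end{equation}
By (iii) and \eqref{step}, both functions are at most $h+Cm\Lambda$ on the whole disc $|\zeta|\leq1$. Thus (ii) and Lemma \ref{L_two} show that \eqref{upper} holds for all $|\zeta|\leq12\eta$, with a larger $C$.

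Since $t_0$ is good, \eqref{step} shows that the function $F=\psi_{j-1}w_{n+1}\cdots w_j$ satisfies $\log|F|\geq h-Cm\eta\Lambda$ at $\zeta=0$. By \eqref{cartan} the same bound, with a larger $C$, holds on a circle $\Gamma$ centred at $0$ whose radius lies in $[\eta,2\eta]$. Using the upper bounds for the factors of $F$, we get on $\Gamma$
$$
\log|\psi_{j-1}|\geq h-Cm\eta\Lambda,\qquad\log|w_i|\geq-Cm\eta\Lambda\quad(n<i\leq j).
$$
As $m\eta\to0$ when $\eta\to0$, we can now fix $\eta$ so that $Cm\eta<1/4$ in these estimates and in \eqref{upper}. Together with (iv), we obtain on $\Gamma$
$$
|\psi_{j+1}|<|\psi_{j-1}|,\qquad|V_i|\geq\sqrt\la\quad(0\leq i\leq j).
$$

\emph{Step 4: zeros.} We have $V_j\psi_j=\psi_{j-1}+\psi_{j+1}$. By (i) and Rouch\'e's theorem, $\psi_{j-1}$ has a zero inside $\Gamma$. Moreover, $|\psi_j|\leq|\psi_{j-1}|$ on $\Gamma$.

Suppose that $0\leq i<j$, that $\psi_i$ has a zero inside $\Gamma$, and that $|\psi_{i+1}|\leq|\psi_i|$ on $\Gamma$. Then Rouch\'e's theorem shows that $\psi_{i-1}=V_i\psi_i-\psi_{i+1}$ has a zero inside $\Gamma$, and $|\psi_i|\leq|\psi_{i-1}|$ on $\Gamma$ by \eqref{phases}. By induction $\psi_{-1}$ has a zero inside $\Gamma$. This contradicts (v).
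\end{proof}

\section{Proof of Theorem \ref{T1}}
We use the pair $(\psi_{-1},\psi_0)=(0,1)$, and regard $\psi_n$, $u_n$ and $N_n$ as functions on $\T^2$. Note that
\begin{equation}\label{sandwich}
\limsup_{l\to\infty}\frac1l\int u_l\,dx\leq L(V)\leq\int\log(|V|+1)\,dx .
\end{equation}
If $\min|w|\geq\delta_0$, then \eqref{phases} gives $|\psi_{l+1}|\geq(|V(T^lx)|-1)|\psi_l|$ for all $l\geq0$, and both sides of \eqref{sandwich} are $\int\log|V|+O(1/\la)$. So we assume that $\min|w|<\delta_0$, and take $\eta,\sigma,k$ as in Lemma \ref{L_geom}. Put $M=\lceil\log^2\la\rceil$.

\begin{lemma}\label{L_count}
Let $n$ be a positive multiple of $m_0$, and put $n_i=n+ik$. Let $X$ be the set where $N_{n_i}\leq\sqrt k$ for $0\leq i\leq M$ and $u_{n_{i+1}}\leq u_{n_i}-k$ for $0\leq i<M$. Then $|X|\leq(1-c_*)^M$.
\end{lemma}
\begin{proof}
Parametrize a segment in direction $e_u$ by $t\in[0,1]$. Take nested partitions of $[0,1]$ whose $i$th generation consists of intervals with lengths between $b^{-n_i}/8$ and $b^{-n_i}/4$. Call an interval \emph{bad} if it meets $X$.

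Let $I$ be a bad interval of generation $i<M$, and let $s\in I\cap X$. If $J\subset I$ belongs to the next generation and $s'\in J\cap X$, then for all $t\in J$,
$$
u_{n_{i+1}}(t)\leq u_{n_{i+1}}(s')+\sqrt k\leq u_{n_i}(s')\leq\max_{|z-s|\leq2b^{-n_i}}u_{n_i}.
$$
Apply Lemma \ref{L_geom} to the pair $(\psi_{n_i-1},\psi_{n_i})$, rescaled at $s$. It shows that the bad subintervals of $I$ fill a proportion at most $1-c_*$ of $I$. So $X$ has measure at most $(1-c_*)^M$ on each such segment, and Fubini's theorem finishes the proof.
\end{proof}

Let $l$ be large, and choose $n$ as in the lemma with $n_M<l\leq n_M+m_0$. Suppose that $|\psi_{l+1}(x)|<|\psi_l(x)|$, and that $|w(T^ix)|\geq\la^{-\eta}$ for $n\leq i\leq l$. By \eqref{phases} the solution then decays by a factor at least $\sqrt\la$ at each step of this time interval. Hence $x\in X$, unless some $N_{n_i}(x)$ exceeds $\sqrt k$. Lemmas \ref{L_v}, \ref{L_compl}(2) and \ref{L_count} give
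$$
\big|\{|\psi_{l+1}|<|\psi_l|\}\big|\leq CMk\la^{-\eta/q}+\frac{CM\log\la}{\sqrt k}+(1-c_*)^M\leq\la^{-c}.
$$

Consequently, for each large $l$ and outside a set of measure $C\la^{-c}$, we have $|\psi_{l-2}|\leq|\psi_{l-1}|$, while $|w|\geq\la^{-\eta}$ at $T^{l-1}x$ and at $T^lx$. At such points \eqref{phases} yields
$$u_{l+1}-u_l=\log|V(T^lx)|+O(1/\la).$$
On the exceptional set we use \eqref{step}, and the fact that $\log|w|$ is bounded in $L^2$ by Lemma \ref{L_v}(1). We obtain
$$\int(u_{l+1}-u_l)\,dx=\int\log|V|\,dx+O(\la^{-c/3}).$$
Lemma \ref{L_v}(1) also gives $\int\log(1+1/|V|)\,dx\leq C\la^{-c}$ and $\int\log|w|\,dx\geq-C$. In view of \eqref{sandwich}, Theorem \ref{T1} follows. \qed

\section{Tangencies}
From now on $V$ is a $C^\infty$ function, and constants may depend on $V$. We fix $R\geq1$ and put
$$K=R+1,\qquad\chi=10K\log b.$$
We assume that $A(0)$ has spectral radius $e^{\chi_0}$ with $\chi_0>\chi$. For $x\in\T^2$ let
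$$B_n^\pm(x)=A(T^{\pm n}x)\cdots A(T^{\pm1}x).$$
For a solution of \eqref{eq}, this matrix takes $(\psi_0,\psi_{\pm1})$ to $(\psi_{\pm n},\psi_{\pm(n+1)})$. Let $s_n^\pm(x)\in\R/\pi\Z$ be the angle of its most contracted direction. The two time directions are symmetric, and we often treat only the forward one and drop the sign.

\subsection{Regular points}
\begin{defi}
The point $x$ is \emph{$(n,\ve)$-regular} if, whenever the product $B_n(x)$ is cut into $r\geq1$ consecutive blocks, the product of their norms is at most $e^{\ve rn}\|B_n(x)\|$. It is \emph{$n$-regular} if this holds with $\ve=(\log b)/5$, and $\|B_n(x)\|\geq e^{\chi n}$.
\end{defi}

\begin{lemma}\label{L_reg}
The following hold when $n$ is large (depending on $\ve$ in (1)).
\begin{enumerate}
\item Let $x$ be $(n,\ve)$-regular and let $x'=x+\beta e_s$ with $|\beta|\leq C$. Then $x'$ is $(n,C\ve)$-regular, and $\log\|B_n(x')\|=\log\|B_n(x)\|+O(\ve n)$.
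\item Let $x$ be $n$-regular. Let $s$ be either $s_{n+1}$, or the preimage of $s_n\circ T$ under $A\circ T$, or the kernel of a row of $B_n$ whose length at $x$ is at least $c\|B_n(x)\|$. Then, on the ball of radius $b^{-2n}$ around $x$, the functions $s$ and $s_n$ are smooth and
$$|D^k(s-s_n)|\leq Cb^{2kn-10Kn}\qquad(0\leq k\leq K).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x$ be $(n,\ve)$-regular, and change each factor of $B_n(x)$ by at most $\theta=Ce^{-4\ve n}$. Expand the new products. A term with $i$ error factors corresponds to a cutting with at most $2i$ additional blocks. Hence $B_n$ changes by at most
$$e^{\ve n}\big((1+\theta e^{2\ve n})^n-1\big)\|B_n\|=o(\|B_n\|),$$
and the bound in the definition persists up to a factor $4$.

In (1), this applies to all factors except the first $O(\ve n)$. Replacing those changes each product of norms by a factor at most $e^{C\ve n}$.

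In (2), it applies to every point of the ball, since the factors change by at most $Cb^{-n}$. By Leibniz' rule we get, for each fixed $k\geq1$,
$$\|D^kB_n\|\leq Cn^kb^{kn}b^{(2k+1)n/5}\|B_n\|\leq Cb^{2kn}\|B_n\|.$$
Near matrices of rank one, the directions in question depend smoothly on $B_n/\|B_n\|$ and on the bounded neighbouring factors. So $|D^ks|+|D^ks_n|\leq Cb^{2kn}$. On the other hand, $|s-s_n|\leq C\|B_n\|^{-2}\leq Ce^{-2\chi n}$. Rescale the ball to unit size and interpolate between $C^0$ and $C^{2K}$.
\end{proof}

\subsection{Homoclinic points}
A point $x\neq0$ is homoclinic if $T^jx\to0$ as $j\to\pm\infty$, that is, if it lies on both lines $\R e_u$ and $\R e_s$ modulo $\Z^2$. Such points are dense, and their orbits accumulate only at $0$.

Consider a time interval on which the distances from $T^jx$ to $0$ have a bounded sum, and are small except at boundedly many times next to its ends. By the usual cone argument,
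\begin{equation}\label{cone}
\text{every block of length $l$ in this interval has norm comparable to }e^{\chi_0l}.
\end{equation}
In particular, a homoclinic point $x$ is $n$-regular in both time directions for all large $n$. By Lemma \ref{L_reg}(2), the Taylor polynomials of degree $K$ of $s_n^\pm$ at $x$ converge. If the limiting directions at $x$ are not vertical, we let $m^\pm_x$ be the limits of the Taylor polynomials of $\tan s_n^\pm$, and put
$$f_x(z)=V(x+z)-m_x^+(z)-m_x^-(z).$$
Here and below, functions of $z=z_ue_u+z_se_s$ are identified with their Taylor polynomials of degree $K$. The polynomials $m^\pm_x$ represent $\psi_{\pm1}/\psi_0$ for the solutions of \eqref{eq} that decay at $\pm\infty$. By Lemma \ref{L_reg}(2), the limiting directions are carried into each other by the cocycle along the orbit.

\begin{defi}
A homoclinic point $x$ is a \emph{tangency of order $n$} if $f_x$ is defined and has no terms of degree less than $n$.
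\end{defi}

The polynomials $m_x^\pm$ depend only on the derivatives of $V$ at the points $T^jx$, $j\neq0$. So we can add any small polynomial to $f_x$ by a $C^\infty$-small change of $V$ in a fixed small ball around $x$.

\begin{lemma}\label{L_glue}
Let $x$ be a tangency of order $n$, where $1\leq n<K$, and let $\Phi$ be the part of degree $n$ of $f_x$. Let $x'$ be a tangency of order $\min(n,2)$ on another orbit. Let
\begin{enumerate}
\item $\Psi=\pm\ell^n$, with $\ell$ any linear form, if $n\geq2$;
\item $\Psi=\kappa\,\partial_uf_{x'}(0)z_u$ or $\Psi=\kappa\,\partial_sf_{x'}(0)z_s$, with $\kappa>0$, if $n=1$.
\end{enumerate}
After an arbitrarily $C^\infty$-small change of $V$ in prescribed neighbourhoods of $x$ and $x'$, there is a tangency $y$ of order $n$ near $x$ such that the part of degree $n$ of $f_y$ is $\Phi+\Psi$.
\end{lemma}
\begin{proof}
For large even $t$, consider the homoclinic point $y=x+T^{-t}x'$. As $t\to\infty$ we have $y\to x$ and $T^ty\to x'$. The rest of the orbit of $y$ avoids fixed small balls around $x$ and $x'$. Along the orbit of $y+z$, write the solution of \eqref{eq} between the sites $0$ and $t$ as
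$$\psi_1=G\psi_0+\psi_t/P,\qquad\psi_{t-1}=\psi_0/P+G'\psi_t .$$
Here $P$ is the lower right entry of $B_{t-1}(y+z)$. Eliminating $\psi_t$, we get
\begin{equation}\label{glue}
f_y=F-\frac{1}{P^2F'},
\end{equation}
provided that $F'(0)\neq0$, where
$$F(z)=V(y+z)-m_y^-(z)-G(z),\qquad F'(z)=V(T^t(y+z))-m^+_{T^ty}(T^tz)-G'(z).$$

By \eqref{cone}, the point $y$ is $l$-regular for $l_0\leq l<t$, with $l_0$ independent of $t$. The same holds backwards from $T^ty$. The limiting directions at $x$ and $x'$ are not vertical, so $|P(0)|$ is comparable to $\|B_{t-1}(y)\|$, and hence to $e^{\chi_0t}$. Since $G$ is the slope of the kernel of the second row of $B_{t-1}$, Lemma \ref{L_reg}(2) shows that $G\to m_x^+$ as $t\to\infty$. The other terms are treated in the same way, and we obtain
$$F\to f_x,\qquad F'\circ T^{-t}\to f_{x'}.$$
Put $\ve=P(0)^{-2}\leq Cb^{-20Kt}$. By the derivative bound in the proof of Lemma \ref{L_reg}, the coefficients of degree $k$ of $P^{-2}/\ve$ are $O(b^{2kt})$.

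We now change $V$ near $x'$, by an amount that tends to $0$ as $t\to\infty$. This affects only $F'$ in \eqref{glue}.

In case (1), define $\rho$ by $\rho^{n+3/2}=\ve$; then $\rho^{1/2}b^{2t}\to0$. Make the affine part of $F'$ equal to $\mp\rho^{3/2}(1-\ell(z)/\rho)$. This is a small change, because $x'$ has order $2$ and $\rho^{1/2}b^t\to0$. The coefficients of degree $k\geq2$ of $F'$ are $O(b^{kt})$. So in the variable $\zeta=z/\rho$ we have, coefficient by coefficient,
$$-\frac1{P^2F'}=\pm\rho^n\Big(\frac{1}{1-\ell(\zeta)}+o(1)\Big).$$
In the variable $z$, the terms of degree less than $n$ tend to $0$, and the term of degree $n$ tends to $\pm\ell^n$.

In case (2), make the constant term of $F'$ equal to $\beta=(\ve b^t/\kappa)^{1/2}$. Since $\ve b^{2t}/\beta\to0$, the constant term of $-1/(P^2F')$ tends to $0$, and its linear term tends to $\kappa\,\partial_uf_{x'}(0)z_u$. For the other choice of $\Psi$ we reverse time.

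In both cases the terms of degree at most $n$ of $f_y$ tend to $\Phi+\Psi$. A small change of $V$ near $x$ removes the error.
\end{proof}

\begin{lemma}\label{L_tang}
Let $\mathcal U\subset C^\infty(\T^2,\R)$ be open and non-empty. For every large $\la$ there are $v\in\mathcal U$ and $E\in\R$ such that $V=\la v-E$ satisfies $\chi_0>\chi$ and has a tangency of order $K$.
\end{lemma}
\begin{proof}
Take a non-constant $v\in\mathcal U$. Choose $a\neq v(0)$ strictly between $\min v$ and $\max v$, such that $a$ is a regular value of the restrictions of $v$ to the dense lines $\R e_u$ and $\R e_s$. Each of these lines crosses the level $a$ in both directions. So the level set contains infinitely many points of each of the four kinds $\partial_uv>0$, $\partial_uv<0$, $\partial_sv>0$, $\partial_sv<0$.

Pick a large number, depending on $K$, of points of each kind. Approximate them by homoclinic points $x_i$ on distinct orbits. After a small change of $v$, we have $v(x_i)=a$, and $v\neq a$ at all other points of the closures of these orbits.

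Let $E=\la a$. Then $\chi_0\to\infty$ as $\la\to\infty$. At the other points of the orbits we have $|V|\geq c\la$. Therefore the continued fractions
$$\cfrac{1}{V\circ T^{\pm1}-\cfrac{1}{V\circ T^{\pm2}-\cdots}}$$
show that the constant and linear terms of $m^\pm_{x_i}$ are $O(1/\la)$. A change of $v$ of size $O(\la^{-2})$ near each $x_i$ turns it into a tangency of order $1$ of the same kind. We now keep $\la$ fixed.

With at most two applications of Lemma \ref{L_glue}(2), using points $x'$ of suitable kinds, we can cancel the linear part of a tangency of order $1$. This produces as many tangencies of order $2$ as we need. Every binary form of degree $n$ is a signed sum of at most $n+1$ $n$th powers of linear forms. So, for $2\leq n<K$, at most $n+1$ applications of Lemma \ref{L_glue}(1) raise the order of a tangency from $n$ to $n+1$. At each step we take the supports disjoint from the closures of the other orbits in use.
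\end{proof}

\section{Proof of Theorem \ref{T2}}
Let $x_*$ be a tangency of order $K$ for $V$, and let $O$ be the closure of its orbit. We say that $V$ is \emph{non-resonant} if, for a.e.\ $\alpha\in\R$, equation \eqref{eq} has no non-zero $\ell^2$ solution for $x=\alpha e_u$ or for $x=\alpha e_s$.

\begin{lemma}\label{L_nonres}
One can make $V$ non-resonant by an arbitrarily $C^\infty$-small change supported away from $O$.
\end{lemma}
\begin{proof}
Let $\varphi\geq0$ be a smooth function which vanishes near $O$ and is positive on a set of measure greater than $1/2$. Consider the family $V+\tau\varphi$. For a.e.\ $\alpha$ the orbit of $x=\alpha e_u$ is dense, so $\varphi$ is positive at two consecutive points of it. Hence every non-zero $\ell^2$ solution has positive norm for the scalar product $\sum_j\varphi(T^jx)\psi_j\psi_j'$. Solutions for different values of $\tau$ are orthogonal for this scalar product, so they exist for only countably many $\tau$. The same holds for $\alpha e_s$. By Fubini's theorem, $V+\tau\varphi$ is non-resonant for a.e.\ $\tau$.
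\end{proof}

\begin{lemma}\label{L_drop}
There is a $c_0>0$, depending only on $T$, with the following property. If $V$ is non-resonant and $L(V)>\chi$, then there are smooth functions $\tilde V$, arbitrarily $C^R$-close to $V$ and equal to $V$ near $O$, such that $L(\tilde V)\leq(1-c_0)L(V)$.
\end{lemma}
\begin{proof}
Write $L=L(V)$. Let $m$ be large and even, put $\delta=b^{-m}$, and let
$$Q=\{x_*+\alpha\delta e_u+\beta\delta e_s:|\alpha|,|\beta|\leq1\}.$$

\emph{Step 1: most points of $Q$ are regular.} By the ergodic theorems, almost every point is $(n,\ve)$-regular for each $\ve>0$ and all large $n$, and satisfies $\log\|B_n\|=Ln+o(n)$. By Lemma \ref{L_reg}(1) these properties are constant along stable lines. So they hold at $\alpha e_u$ for a.e.\ $\alpha$.

At such a point, consider the solution which decays like $e^{\chi_0j}$ as $j\to-\infty$. By non-resonance, for a.e.\ $\alpha$ it does not decay as $j\to+\infty$, and so by Oseledets' theorem it grows at the rate $L$. Put $a_l=\chi_0$ for $l\leq0$ and $a_l=L$ for $l>0$. Together with \eqref{cone}, we conclude that the block of the cocycle over the times $(i,j]$ along the orbit of $\alpha e_u$ has norm
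$$\exp\big(a_{i+1}+\dots+a_j+o(|i|+|j|)\big).$$
When $j\leq0$ the error term is in fact bounded. By Egorov's theorem these estimates are uniform for $\alpha$ in a set $Y^+$ that fills $99\%$ of $[-1,1]$.

Since $x_*\in\R e_s$ modulo $\Z^2$, the point of $Q$ with coordinates $(\alpha,\beta)$ differs from $T^{-m}(\alpha e_u)$ by a bounded multiple of $e_s$. So Lemma \ref{L_reg}(1) transfers the estimates to this point, uniformly in $m$. We argue in the same way backwards in time, with the roles of $\alpha$ and $\beta$ exchanged. The result is a set $Y\subset Q$ with $|Y|\geq0.98|Q|$, and an $n_0$ independent of $m$, such that $x_*$ and all points of $Y$ are $n$-regular in both time directions for all $n\geq n_0$. Moreover, uniformly on $Y$,
\begin{equation}\label{growth}
\log\|B_n^\pm\|=Ln+o(n)+O(m).
\end{equation}

\emph{Step 2: returns to $Q$.} The non-zero points of $\Z^2$ satisfy $|z_uz_s|\geq c$. So a rectangle with sides along $e_u,e_s$ and area $S$ contains at most $C(1+S)$ of them. Thus $T^jQ\cap Q$ has at most $C(1+\delta^2b^{|j|})$ components, each of area at most $C\delta^2b^{-|j|}$. This gives
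$$|T^jQ\cap Q|\leq C(b^{-|j|}+\delta^2)|Q|,$$
with $C$ depending only on $T$. For each fixed $j\neq0$ the intersection is empty when $m$ is large, because $x_*$ is not periodic. Hence there is a $c_2=c_2(T)>0$ such that, with $N=\lfloor c_2\delta^{-2}\rfloor$, at most one tenth of $Q$ returns to $Q$ at a time $0<|j|\leq N$.

\emph{Step 3: the perturbation.} Let $\theta_n$ be smooth functions which equal $1$ on $Y$, are supported within distance $b^{-2n}$ of $Y$, and satisfy $|D^k\theta_n|\leq Cb^{2kn}$. With $n_1=\lfloor m/3\rfloor$, we define on $Q$
$$
S^\pm=s^\pm_{n_1}+\sum_{n=n_1}^{N-1}\theta_n\,(s^\pm_{n+1}-s^\pm_n).
$$
These functions are smooth, and they equal $s_N^\pm$ on $Y$. By Lemma \ref{L_reg}(2), the sum has $C^K$ norm at most $Cb^{-8Kn_1}\leq C\delta^K$.

For $n\leq n_1$, the set $Q$ lies in the ball of radius $b^{-2n}$ around $x_*$. So the same lemma shows that $s^\pm_{n_1}$ is bounded in $C^K(Q)$, and that its Taylor polynomial at $x_*$ is within $C\delta^K$ of the limiting one. Since $x_*$ is a tangency of order $K$, Taylor's formula now shows that $F=V-\tan S^+-\tan S^-$ satisfies
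$$|D^kF|\leq C\delta^{K-k}\quad\text{on }Q\qquad(0\leq k\leq R).$$
Let $\theta$ be a fixed smooth function of $(\alpha,\beta)$ which vanishes near the centre and near the boundary of $Q$, and equals $1$ on nine tenths of $Q$. Put $\tilde V=V-\theta F$. Then $\|\tilde V-V\|_{C^R}\leq C\delta$, and $\tilde V=V$ near $O$.

\emph{Step 4: the exponent drops.} Let $W$ be the set of $x\in Y$ with $\theta(x)=1$ that do not return to $Q$ at any time $0<|j|\leq N$. Then $|W|\geq|Q|/2$. Let $\tilde A$ be the cocycle defined by $\tilde V$, and let $J$ be the matrix that exchanges the two coordinates. Since $JAJ=A^{-1}$, for $x\in W$ we have
$$\tilde A^{2N+1}(T^{-N}x)=B_N^+(x)\,\tilde A(x)\,JB_N^-(x)^{-1}J .$$
The last factor $JB_N^-(x)^{-1}J$ has its most expanded image direction along $(\tan s_N^-,1)$. Since $\tilde V(x)=\tan s_N^++\tan s_N^-$, the matrix $\tilde A(x)$ maps this vector to $(1,\tan s_N^+)$, which is the most contracted direction of $B^+_N$. As $m=O(\log N)$, it follows from \eqref{growth} that
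\begin{equation}\label{cancel}
\|\tilde A^{2N+1}(T^{-N}x)\|\leq C\Big(\frac{\|B_N^+\|}{\|B_N^-\|}+\frac{\|B_N^-\|}{\|B_N^+\|}\Big)=e^{o(N)}.
\end{equation}

Next, there is a function $\Delta\geq0$ with $\int\Delta\,dx=o(N)$ such that, at every point, each block of $\tilde A^{3N}$ of length $l$ has norm at most $e^{Ll+\Delta}$. To see this, cut $[0,3N)$ into pieces of a fixed large length $j$. Then use that $j^{-1}\log\|A^j\|\to L$ in $L^1$, and that $\tilde A\to A$ uniformly as $m\to\infty$.

The sets $T^{-i}W$, $N\leq i<2N$, are disjoint, and their union has measure at least some $c_3=c_3(T)>0$. On this union, \eqref{cancel} gives $\log\|\tilde A^{3N}\|\leq LN+2\Delta+o(N)$. Elsewhere we have $\log\|\tilde A^{3N}\|\leq3LN+\Delta$. By \eqref{LE},
$$L(\tilde V)\leq(1-2c_3/3)L+o(1),$$
and the lemma follows with $c_0=c_3/2$.
\end{proof}

We can now prove part (1) of the theorem. For large $\la$, take $E$ and a tangency $x_*$ as in Lemma \ref{L_tang}. Let $\mathcal V$ be the set of all $V=\la v-E$, $v\in\mathcal U$, for which $\chi_0>\chi$ and $x_*$ is a tangency of order $K$. This set is non-empty. Let $L_*$ be the infimum of $L$ over $\mathcal V$, and suppose that $L_*>\chi$.

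Choose $V\in\mathcal V$ with $(1-c_0)L(V)<L_*$. By Lemma \ref{L_nonres} and upper semicontinuity, we may assume that $V$ is non-resonant. Lemma \ref{L_drop} then gives $\tilde V\in\mathcal V$ with $L(\tilde V)<L_*$, a contradiction. Hence $L_*\leq\chi<11(R+1)\log b$.

For part (2), let $\mathcal O_k$ be the set of $v\in C^\infty(\T^2,\R)$ such that $L(\la v-E)<g(\la)$ for some $\la>k$ and some $E$. It is open, by upper semicontinuity. Every non-empty open subset of $C^\infty$ contains a non-empty $C^R$-open set for some $R$, so $\mathcal O_k$ is dense by part (1). The intersection of the sets $\mathcal O_k$ is the required residual set. \qed

\begin{thebibliography}{99}
\bibitem{adz1} A. Avila, D. Damanik, Z. Zhang, Schr\"odinger operators with potentials generated by hyperbolic transformations: I---positivity of the Lyapunov exponent. Invent. Math. 231 (2023).
\bibitem{adz2} A. Avila, D. Damanik, Z. Zhang, Schr\"odinger operators with potentials generated by hyperbolic transformations: II. Large deviations and Anderson localization. arXiv:2402.00215.
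\bibitem{b} K. Bjerkl\"ov, Positive Lyapunov exponent for some Schr\"odinger cocycles over strongly expanding circle endomorphisms. Comm. Math. Phys. 379 (2020).
\bibitem{bo} J. Bochi, Genericity of zero Lyapunov exponents. Ergodic Theory Dynam. Systems 22 (2002).
\bibitem{bv} C. Bocker-Neto, M. Viana, Continuity of Lyapunov exponents for random two-dimensional matrices. Ergodic Theory Dynam. Systems 37 (2017).
\bibitem{bs} J. Bourgain, W. Schlag, Anderson localization for Schr\"odinger operators on $\Z$ with strongly mixing potentials. Comm. Math. Phys. 215 (2000).
\bibitem{c1} N. Chiem, Uniform positivity of the Lyapunov exponent for $C^1$ monotone potentials generated by the cat map. Preprint.
\bibitem{c2} N. Chiem, Uniform positivity of Lyapunov exponents for anti H\"older potentials. arXiv:2606.10033.
\bibitem{cs} V. Chulaevsky, T. Spencer, Positive Lyapunov exponents for a class of deterministic potentials. Comm. Math. Phys. 168 (1995).
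\bibitem{df} H. Donnelly, C. Fefferman, Nodal sets of eigenfunctions on Riemannian manifolds. Invent. Math. 93 (1988).
\bibitem{gst} S. Gonchenko, D. Turaev, L. Shilnikov, Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps. Nonlinearity 20 (2007).
\bibitem{h} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2. Comment. Math. Helv. 58 (1983).
\bibitem{l} B. Ya. Levin, Lectures on entire functions. Transl. Math. Monogr. 150, Amer. Math. Soc., 1996.
\bibitem{shs} M. Shamis, T. Spencer, Bounds on the Lyapunov exponent via crude estimates on the density of states. Comm. Math. Phys. 338 (2015).
\bibitem{ss} E. Sorets, T. Spencer, Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials. Comm. Math. Phys. 142 (1991).
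\bibitem{v} M. Viana, Multidimensional nonhyperbolic attractors. Publ. Math. IH\'ES 85 (1997).
\bibitem{wy} Y. Wang, J. You, Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles. Duke Math. J. 162 (2013).
\bibitem{zl} G. Zhang, X. Li, Positive Lyapunov exponent for some Schr\"odinger cocycles over multidimensional strongly expanding torus endomorphisms. Nonlinearity 36 (2023).
\bibitem{z} Z. Zhang, Uniform positivity of the Lyapunov exponent for monotone potentials generated by the doubling map. Comm. Math. Phys. 405 (2024).
\end{thebibliography}

\end{document}
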